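\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title{Sharp Picard bounds for log Calabi-Yau surfaces:\\ from Farey fractions to tensor multiplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the largest Picard number of a rational $\frac1n$-log canonical log Calabi-Yau surface pair for every $n\geq6$. It is $(2n+4)\Phi(n)+2$, where $\Phi$ is the summatory totient function, and exactly one surface attains it. No condition on the index of the pair is needed. For $n=6$, this replaces the bound of $568$ of Birkar and Lee by $194$. For smooth F-theory bases without non-minimal points, we also establish a sharp gap in the tensor spectrum: either $T=193$ and the base is the known extremal surface, or $T\leq182$.
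\end{abstract}

\section{Introduction}

How large can the Picard number of a log Calabi-Yau surface be, once its singularities are controlled? Alexeev's boundedness theorem~\cite{Al} shows that the answer is finite. Its value matters in physics, because F-theory on an elliptic Calabi-Yau threefold with smooth base $Z$ has
\begin{equation}
T=\rho(Z)-1
\end{equation}
tensor multiplets, and $Z$ carries a boundary $B$ for which $(Z,B)$ is $\frac16$-lc and $12(K_Z+B)\sim0$~\cite{BL}. The existing bounds rest on different hypotheses:
\begin{itemize}
\item For rational $\frac16$-lc pairs with $12(K_Z+B)\sim0$, Birkar and Lee proved $\rho(Z)\leq568$~\cite{BL}. This is the main theorem reviewed in~\cite{Lee}.
\item For $\ep$-lc pairs, Alexeev and Mori obtained a bound of order $\ep^{-5}$~\cite{AMo}. Bie recently showed that the optimal order for smooth rational log Calabi-Yau pairs is $\ep^{-3}$~\cite{Bie}.
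\item In F-theory, $T=193$ is realized~\cite{AM,CPR} and is the maximum in the toric enumeration of~\cite{MT}. Kim, Vafa and Xu derived $T\leq193$ from physical assumptions, including the completeness of the classification of superconformal and little string theories~\cite{KVX}.
\end{itemize}

We compute the exact maximum. Put $\Phi(n)=\varphi(1)+\dots+\varphi(n)$. Take the toric surface whose rays are all the primitive vectors in the triangle with vertices $(-1,0)$ and $(n,\pm n(n+1))$. Blow up one general point on each of the two curves with rays $(1,\pm(n+1))$, and call the result $Z_n$. The surface $Z_6$ is the known base with $T=193$.

\begin{theorem}\label{main}
Let $n\geq6$. Let $(Z,B)$ be a complex projective $\frac1n$-lc pair, with $Z$ a rational surface, $B$ an effective $\mathbb R$-divisor and $K_Z+B\equiv0$. Then
\begin{equation}
\boxed{~\rho(Z)\leq(2n+4)\,\Phi(n)+2\,.~}
\end{equation}
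Equality is attained by $Z_n$ and by no other surface.
\end{theorem}

The maxima for $n=6,7,8$ are $194,326,442$. By monotonicity in $\ep$, the maximum for $\ep$-lc pairs is asymptotic to $6/(\pi^2\ep^3)$ as $\ep\to0$. For Weierstrass models the argument also gives the second largest value.

\begin{theorem}\label{gap}
Let $Z$ be a smooth projective rational surface with sections $F\in H^0(Z,-4K_Z)$ and $G\in H^0(Z,-6K_Z)$. Assume that at no point do $F$ and $G$ have multiplicities at least $4$ and $6$, respectively. Then either $Z\cong Z_6$ and $T=193$, or $T\leq182$. Both $193$ and $182$ occur.
\end{theorem}

From~\cite{BL} we take the strategy of ruling $Z$, counting primitive lattice vectors in its fibers, and charging them to a global budget. We describe a fiber by its tree of valuations~\cite{FJ,BR} and the weight function on that tree~\cite{MN}. Our budget is an explicit form of the canonical bundle formula for a ruling, whose moduli part was studied in~\cite{Ka}. The sharp constant comes from showing that branches of the tree are paid for by lost lattice points, and from changing the direction in which the lattice is sliced when a fiber has components of large multiplicity.

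Section~\ref{sec:setup} sets up the dictionary and the budget. Section~\ref{sec:fiber} bounds a single fiber, and Section~\ref{sec:global} proves Theorem~\ref{main}. Section~\ref{sec:tensor} proves Theorem~\ref{gap}, and Section~\ref{sec:outlook} concludes.

\section{Log Calabi-Yau surfaces and the tree of a fiber}\label{sec:setup}

Throughout, $n\geq6$ and
\begin{equation}
\ep=\tfrac1n,\qquad\Phi=\Phi(n),\qquad h=\tfrac12\Phi(2n),\qquad e=\left\lfloor\tfrac{n+3}6\right\rfloor\leq\tfrac n4 .
\end{equation}

\subsection{Fiber components and their dictionary}

Write $a(E)$ for the log discrepancy of a divisor $E$ over $Z$. We replace $(Z,B)$ by its terminal model, which increases $\rho$ unless it is an isomorphism. Then $Z$ is smooth, $B\geq0$, and the curves on $Z$ are exactly the divisors with $a(E)\leq1$. Leaving $\PP^2$ aside, choose a ruling $p:Z\to\PP^1$. If the fiber over $x$ has $N_x+1$ components, then
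\begin{equation}
\rho(Z)=2+\sum_xN_x .
\end{equation}

Write the function field as $\CC(t,z)$, with $t$ a coordinate on the base. On the geometric generic fiber, $B$ becomes $\sum_jb_j[z_j]$ with $\sum_jb_j=2$. Put $a_j=1-b_j$, ordered so that $\ep\leq a_1\leq a_2\leq\cdots$, and put $\lambda=a_1+a_2$.

Fix $x$, with local parameter $t_x$. For a Puiseux series $\zeta$ in $t_x$ and a real number $r$, let $(\zeta,r)$ be the disc $\{\ord(z-\zeta)\geq r\}$. We use the following standard facts~\cite{FJ,BR}. The discs form a tree with length element $|dr|$, and the $z_j$ are among its ends. Galois orbits of discs with rational $r$ correspond bijectively to divisors $E$ over $Z$ lying above $x$. The multiplicity $m=\ord_Et_x$ is the least positive integer such that $mr\in\ZZ$ and the disc has a center in $\CC((t_x^{1/m}))$. The points with $m=1$, called \emph{integer points}, are the vertices of the Galois-fixed subtree, whose edges have length one.

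The function $w=a(E)/m$ is given by
\begin{equation}\label{w}
w(\zeta,r)=c_x+r-\sum_{z_j\neq\infty}b_j\min\{r,\ord(\zeta-z_j)\},\qquad\sum_x(1-c_x)=2 .
\end{equation}
To see this, let $P_H\in\CC(t)[z]$ be the monic equation of a horizontal component $H\neq\{z=\infty\}$ of $B$. The divisor $B+\dv(dt\wedge dz)-\sum b_H\dv P_H$ is vertical and numerically trivial, so it is pulled back from a divisor of degree zero. Evaluating along $E$, with $1+\ord_E(dt\wedge dz)=m(1+\ord_xdt+r)$, gives~\eqref{w}.

Call a rational point \emph{counted} if $mw\leq1$. Thus $N_x+1$ is the number of orbits of counted points. Every fiber has a counted integer point, namely the component met by a section.

The \emph{weight} of a direction at a point of the tree is the sum of the $b_j$ over the $z_j$ in that direction. By~\eqref{w}, the slope of $w$ in a direction of weight $\beta$ is $1-\beta$. Hence $w$ is convex on every path and attains a minimum $w_x\in(0,1]$. The set of minima is convex and Galois stable. We choose in it a Galois-fixed rational point $\xi_x$, and take an integer point if possible.

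The \emph{main line} is a line through $\xi_x$ in the fixed subtree which, going outwards, takes the heaviest available directions at each integer point. After a M\"obius transformation over $\CC((t_x))$ it is $\{(0,r)\}$. The other directions at its points are \emph{side directions}. At $r=y/m$ in lowest terms they form orbits of size $m$. Away from $\xi_x$ they have weight at most $\frac12$, because the total weight ahead is at most $1$. At $\xi_x$ at most one orbit has weight above $\frac12$, and that weight is at most $\frac23$ unless $m(\xi_x)=2$. We call the fiber \emph{folded} if it exceeds $\frac23$.

On the half-plane $m\geq0$, the function $A(m,y)=m\,w(0,y/m)$ is convex and piecewise linear. The values $A(0,\pm1)$ are the asymptotic slopes of $w$. We have
\begin{equation}
A(V)\geq\ep\quad\text{for primitive }V,\qquad A(0,\pm1)\leq1 .
\end{equation}
The two linear pieces meeting along a primitive vector $V$ differ by $\beta_V\det(V,\cdot)$, up to sign. Here $\beta_V$ is the sum of the side weights at $V$, one from each orbit. In particular $\sum m(V)\beta_V\leq2$.

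\subsection{A global budget}

\begin{lemma}\label{budget}
Put $\Theta=2n$ if $\lambda<\frac{1+\ep}2$, and $\Theta=\frac{36}{35}(n+\frac{19}5)<2n$ otherwise. Let $s$ be the slope of $w$ away from $\xi_x$. There are numbers $\delta_x\geq0$ such that, with $\eta_x=1-w_x+\delta_x$,
\begin{equation}\label{sum}
\sum_x\eta_x=2,\qquad\int_{\rm tree}(1-ns)_+\leq\Theta\,\delta_x .
\end{equation}
\end{lemma}

\begin{proof}
Choose $z$ so that all $z_j$ are finite. Let $\omega_{jk}\geq0$ be symmetric and Galois invariant, with $\sum_{k\neq j}\omega_{jk}=b_j$. The distance from $\xi_x=(\zeta,r)$ to the line joining $z_j$ and $z_k$ is
\[
d_{jk}=\ord(z_j-z_k)+r-\min\{r,\ord(\zeta-z_j)\}-\min\{r,\ord(\zeta-z_k)\}.
\]
Define
\[
\delta_x=\sum_{j<k}\omega_{jk}d_{jk}=w_x-c_x+\sum_{j<k}\omega_{jk}\ord_x(z_j-z_k).
\]
The product formula and~\eqref{w} give the first claim. Also $\delta_x=\int\omega(I)$, where $I$ is the set of $z_j$ beyond the point of integration and $\omega(I)$ is the sum of $\omega_{jk}$ over pairs in $I$. The set $I$ has weight $1-s$. It therefore suffices to choose $\omega$ so that $\Theta\,\omega(I)\geq1-ns$ whenever $0\leq s<\ep$.

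If $\lambda<\frac{1+\ep}2$, take $\omega_{12}=1-\lambda$, $\omega_{1j}=a_2b_j/\lambda$ and $\omega_{2j}=a_1b_j/\lambda$ for $j\geq3$, and zero otherwise. Then $I$ contains exactly one of $z_1,z_2$, say $z_i$, and
\[
\omega(I)=\frac{1-s/a_i}{1/a_1+1/a_2}\geq\frac{1-ns}{2n}.
\]

Otherwise put $\Theta_0=2+\sum b_j/a_j$ and $\omega_{jk}=b_jb_k(a_j^{-1}+a_k^{-1})/\Theta_0$. The row sums are $b_j$. By convexity, $\sum_Ib_j/a_j$ is largest for the weights $(1-\ep,\ep-s)$. Hence
\begin{equation}\label{loss}
\Theta_0\,\omega(I)=1-s-s\sum_I\frac{b_j}{a_j}\geq(1-ns)\Big(1-\frac{s\ep}{1-\ep+s}\Big)\geq\frac{35}{36}(1-ns).
\end{equation}
Since $\sum_{j\geq3}b_j=\lambda$, we have
\begin{equation}\label{theta}
\Theta_0\leq1+\frac1{a_1}+\frac{1+a_1}{a_2},\qquad a_2\geq\max\Big\{a_1,\frac{1+\ep}2-a_1\Big\}.
\end{equation}
The resulting bound is convex for $\ep\leq a_1\leq\frac{1+\ep}4$ and decreasing afterwards. Its values at the two endpoints are $n+3+\frac4{n-1}$ and $2+\frac8{1+\ep}$. Both are at most $n+\frac{19}5$.
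\end{proof}

At distance $d$ from $\xi_x$ along a ray, we therefore have
\begin{equation}\label{growth}
w\geq w_x+\int_0^d\min(s,\ep)\geq w_x+\ep(d-J),\qquad J=\int_{\rm ray}(1-ns)_+ .
\end{equation}

\subsection{Lattice counts}

A half-open unit interval contains $\Phi(k)$ fractions of denominator at most $k$. Let $P(a,s)$ be the number of coprime positive pairs $(u,v)$ with $ua+vs\leq1$. Then $P(\ep,\ep)=\Phi-1$. Splitting along $u=v$, for $n$ and for $2n$, gives
\begin{equation}
P(\ep,2\ep)=\tfrac12\Phi-1,\qquad P(\ep,\tfrac\ep2)=h-1 .
\end{equation}
It follows that $\Phi(\lfloor n/2\rfloor)\leq\Phi/2$ and $h\geq\Phi+1$. Also $P(a,1-\beta)=\lfloor\beta/a\rfloor$ whenever $a+2(1-\beta)>1$.

For a cone $C$ in the half-plane $m>0$, define
\begin{equation}
\sigma(C)=\#\{V\in C:A(V)\leq1\}+\sum_{V\in C}\lfloor\beta_V/A(V)\rfloor ,
\end{equation}
where $V$ runs over primitive vectors. A \emph{supporting form} at $V$ is a linear form $\Lambda\leq A$ with $\Lambda(V)=A(V)$.

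\begin{lemma}\label{absorb}
Let $C$ be the open cone spanned by primitive vectors $V,Q$, with $A(Q)\leq1$. Let $\Lambda$ be a supporting form at $V$. Write the piece of $A$ on $C$ next to $V$ as $\Lambda+\beta'|\det(V,\cdot)|$, and put $\sigma'=\sigma(C)+\lfloor\beta'/A(V)\rfloor$.

\emph{(a)} $\sigma'$ is at most the number of primitive vectors in $C$ with $\Lambda\leq1$.

\emph{(b)} Suppose $\Lambda(Q)\geq0$. Choose a lattice basis $(U,Q)$ with $V$ on the ray of $U+r_0Q$. Put $u(r)=A(U+rQ)$ and $\tilde u(r)=u(r_0)+\int_{r_0}^r\min(u',\ep)$. Then $\sigma'-1$ is at most the number of fractions $r>r_0$ with denominator at most $1/\tilde u(r)$.
\end{lemma}

\begin{proof}
(a) Start from $\Lambda$ and cross the break rays one at a time. At a break $W$ the form changes from $\Lambda_0$ to $\Lambda_1=\Lambda_0+\beta|\det(W,\cdot)|$. The line $|\det(W,\cdot)|=1$ meets the cone $(W,Q)$ in a half-line starting at $Q/d$ for some $d\geq1$, where $\Lambda_1\leq1$. Its lattice points are primitive, and $\Lambda_1$ grows by $A(W)$ from one to the next. So at least $\lfloor\beta/A(W)\rfloor$ of them satisfy $\Lambda_0\leq1<\Lambda_1$. These vectors have $\Lambda\leq1<A$, and different breaks give different vectors.

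(b) If $\Lambda(Q)\geq\ep$, apply (a). Otherwise apply (a) at the first point where the right slope of $u$ reaches $\ep$, with the supporting form of slope $\ep$. The jumps not accounted for have total $\beta$ at most $\ep$, so their quotients $\beta/A$ add up to at most $1$. Splitting one jump inside a floor costs less than $1$. The excess is thus an integer smaller than $2$.
\end{proof}

If $\Lambda$ is the piece of $A$ on the other side of $V$, then $\beta'=\beta_V$. If the lemma is used on both sides of $V$ with the same $\Lambda$, splitting $\beta_V$ costs at most $1$. Finally, suppose that in (b) $r_0\leq R$ are integers and $\tilde u\geq\ep+\ep(r-R)_+$. The fractions beyond $R$ then number at most $P(\ep,\ep)$, so
\begin{equation}\label{ray}
\sigma'\leq(R-r_0+1)\Phi .
\end{equation}

\begin{lemma}\label{side}
An orbit of side directions of weight $\beta<1$ each, at a point with $mw=a$, contains at most $P(a,1-\beta)$ counted orbits.
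\end{lemma}

\begin{proof}
Replace $t_x$ by $t_x^{1/m}$. This multiplies lengths and $w$ by $m$ and divides the multiplicities in the given direction by $m$. So we may assume that the point is an integer point. If $\beta=0$, a point at distance $d$ with multiplicity $m'$ has $m'w>m'd\geq1$ and is not counted.

In general, use induction on the number of $z_j$ in the direction. Follow the heaviest ray in the fixed subtree. Its side directions contain fewer $z_j$ and have weight below $\frac12$. By induction they contribute at most the floor terms in $\sigma$. Now apply Lemma~\ref{absorb}(a) with $Q=(0,1)$ and $\Lambda(m,y)=am+(1-\beta)y$.
\end{proof}

For $\beta\leq\frac23$, the number $P(a,1-\beta)$ exceeds $\lfloor\beta/a\rfloor$ only by pairs $(u,2)$ with $u\leq n/3$ odd. Hence, unless the fiber is folded,
\begin{equation}\label{Nsigma}
N_x+1\leq\sigma(\{m>0\})+e .
\end{equation}

Let $(E,E')$ be a lattice basis with $m(E),m(E')\geq1$. Call the open cone it spans \emph{small} if $\sigma\leq h-1$, and \emph{large} otherwise.

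\begin{lemma}\label{cones}
If $\sigma>0$ on this cone, then $A(E),A(E')\leq1$. If the cone is large, every supporting form $\Lambda$ at $E$ has $\Lambda(E')<\ep/2$, and symmetrically. At least one of the two halves cut out by $E+E'$ is small.
\end{lemma}

\begin{proof}
If $\sigma>0$, some $V=uE+vE'$ in the cone has $A(V)\leq1$, because $\beta_V\leq2/m(V)\leq1$. We have $m(V)E'=m(E')V\pm(0,u)$, so $A(E')\leq(m(E')+u)/m(V)\leq1$. The same holds for $E$. The second claim follows from Lemma~\ref{absorb}(a), since $P(\ep,\ep/2)=h-1$. For the third, a supporting form at $E+E'$ has $\Lambda(E)+\Lambda(E')\geq\ep$.
\end{proof}

\section{Bounding a single fiber}\label{sec:fiber}

A fiber is \emph{minor} if $w_x>\frac13$ and \emph{major} otherwise. A major fiber that is not folded is \emph{shallow} if $w_x>\frac1{n+1}$ and \emph{deep} otherwise. In a deep fiber, $\xi_x$ lies inside a unit edge of the main line. We call the fiber \emph{mild} if the cone over this edge is small, and \emph{steep} if it is large.

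We will use the inequalities
\begin{equation}\label{num}
\Phi\geq2n,\qquad h<3\Phi,\qquad2h+n+7<\big(\lceil\tfrac n2\rceil+\tfrac12\big)\Phi\quad(\text{the last for }n\geq7).
\end{equation}
The first follows from $\Phi(6)=12$. For $n=6,\dots,10$ one checks the others from
\[
(\Phi,h)=(12,23),\ (18,32),\ (22,40),\ (28,51),\ (32,64).
\]
For $n\geq11$ they follow from $2h\leq\frac32n^2$ and $\Phi>0.27n^2$. These hold because $\varphi(k)\leq k-1$ for $k>1$, $\varphi(k)\leq k/2$ for even $k$, and $2\Phi-1\geq n^2(1-\sum_{q\text{ prime}}q^{-2})>0.54n^2$.

\subsection{Minor fibers}

\begin{lemma}\label{minor}
A minor fiber has $N_x\leq4n\eta_x$. If $w_x>\frac23$, then $N_x\leq2n\eta_x$.
\end{lemma}

\begin{proof}
Counted points have $m\leq2$. By~\eqref{sum} and~\eqref{growth}, on any line through $\xi_x$ the set $\{w\leq\tau\}$, if nonempty, has length at most $2n(\eta_x-1+\tau)$. So the main line has at most $2n\eta_x+1$ counted integer points.

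If $w_x>\frac12$, only integer points are counted. By Lemma~\ref{side}, the side directions contribute at most one, and none if $w_x>\frac23$. When $w_x\leq\frac23$ we have $2n\eta_x\geq1$, so both claims follow.

Let $w_x\leq\frac12$. If the fiber is not folded, the main line has at most $2n\eta_x-n+1$ counted points with $m=2$. The side directions contribute at most $\sum\beta_V/A(V)<6$. Thus $N_x\leq4n\eta_x-n+6$.

If the fiber is folded, the slopes on the main line exceed $\frac13$, so $\xi_x$ is its only counted point with $m=2$. The heaviest ray in the heavy side direction forms a line with its conjugate. Points with $m=2$ on this line are spaced by $\frac12$ and paired by conjugation. They give at most $2n\eta_x-n$ counted orbits besides $\xi_x$, and the directions off this ray give none. The remaining side directions have total weight below $\frac23$ and give at most one. Thus $N_x\leq4n\eta_x-n+2$.
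\end{proof}

\subsection{Fibers controlled by the budget}

For a major fiber put
\begin{equation}\label{L}
L_x=\Theta\delta_x-2n(w_x-\ep),\qquad\ell=\ell_x=\max\{1,\lceil L_x\rceil\}.
\end{equation}

\begin{lemma}\label{flat}
A shallow, folded or mild major fiber satisfies, respectively,
\begin{align}
N_x&\leq(\ell+3)\Phi+1+e,\label{shallow}\\
N_x&\leq(\ell+\tfrac52)\Phi+\tfrac n3,\label{folded}\\
N_x&\leq\min\{\ell+2,\tfrac12(\ell+n+6)\}\,\Phi+h+e.\label{mild}
\end{align}
In particular~\eqref{shallow} also holds for folded fibers, and $N_x\leq(\ell+2)\Phi+h+e$ in all three cases.
\end{lemma}

\begin{proof}
Let $\xi_x$ be at $r_0$ on the main line, and let $\tilde w$ be obtained from $w$ by replacing $s$ with $\min(s,\ep)$. By~\eqref{growth},
\[
\tilde w(r)\geq\ep\pm\ep(r-r_\pm),\qquad r_\pm=r_0\pm\big(J_\pm-n(w_x-\ep)\big),\qquad r_+-r_-\leq L_x .
\]
Choose integers $R_-\leq r_-$ and $R_+\geq r_+$ with $R_+-R_-=\ell+1$.

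\emph{Shallow fibers.} Only denominators up to $n$ occur. Lemma~\ref{absorb}(b), applied on both sides of $\xi_x$, gives $\sigma\leq(\ell+1)\Phi+1+2(\Phi-1)+3$. Now use~\eqref{Nsigma}.

\emph{Mild fibers.} Take the edge to be $[0,1]$. Since $w_x<\ep$, we have $R_-\leq0$ and $R_+\geq1$. The open edge contributes at most $h-1$ and its endpoints $2$. By~\eqref{ray}, the two outer rays contribute at most $(\ell+2)\Phi$. This is the first bound.

Let $s_0,s_1$ be the absolute slopes of $w$ on the edge at its ends. Convexity gives $s_0r_0\geq\ep-w_x$ and $s_1(1-r_0)\geq\ep-w_x$. Since $\ep-w_x\geq\ep/(n+1)$, we get $\lceil\ep/s_0\rceil+\lceil\ep/s_1\rceil\leq n+2$. So the truncated function is at least $2\ep$ on all but $n+2$ of the $\ell$ outer unit intervals in $[R_-,R_+]$. Each of those intervals contributes at most $\Phi/2$, which gives the second bound.

\emph{Folded fibers.} Rescale the heavy side direction as in Lemma~\ref{side} and follow its heaviest ray. This ray and its conjugate both have length halved in the original tree, so $J\leq\Theta\delta_x$. The ray starts at the value $2w_x\geq\ep$. Hence~\eqref{ray} applies with $r_0=0$ and $R=\ell-1$, and this direction contributes at most $\ell\Phi$. The other side directions at $\xi_x$ contribute at most $n/3$.

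The two slopes of the main line at $\xi_x$ are at most $1$ and have sum above $\frac43$. So one exceeds $2\ep$ and the other exceeds $4\ep$. A slope $s$ gives a supporting form with value $w_x+s/2$ at the adjacent integer point. Split each half of the line at that point. By Lemmas~\ref{absorb}(a) and~\ref{cones}, the two halves contribute at most
\[
P(\ep,\ep)+1+P(\ep,2\ep)\qquad\text{and}\qquad2P(\ep,2\ep)+1 .
\]
The sum is $\frac52\Phi-2$.
\end{proof}

\subsection{Steep fibers and the choice of ruling}

For $n=6$ put $M_0=81$ and $M_1=100$. For $n\geq7$ put
\begin{equation}
M_0=(\lfloor\tfrac n2\rfloor+\tfrac52)\Phi+h+\tfrac n4,\qquad M_1=(n+1)\Phi+h+\tfrac{3n}4 .
\end{equation}
In all cases $M_0+\Phi\leq M_1$. Call a steep fiber \emph{long} if $N_x>M_0$.

\begin{lemma}\label{steep}
A steep fiber has $N_x\leq M_1$. A long fiber has $w_x\leq\ep/2$, and the edge containing $\xi_x$ has an endpoint $E$ with $a(E)<\frac14$ at which its absolute slope exceeds $\frac12$.
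\end{lemma}

\begin{proof}
\emph{Choice of an axis.} Start with the cone over the edge, and pass to a large half for as long as there is one. A large cone contains a break ray by Lemma~\ref{cones}, so this Stern--Brocot descent stops. We reach a large cone $(E,E')$ both of whose halves are small, labeled so that $m(E)\leq m(E')$. Write
\[
E'=E_0+iE,\qquad-m(E)<m(E_0)\leq0,\qquad E_j=E_0+jE .
\]
We slice the half-plane parallel to $E$. On the side of $E'$ put $u(r)=A(E_0+rE)$, defined for $r\geq-m(E_0)/m(E)$.

Each open unit interval $(j-1,j)$, intersected with this domain, has $\sigma\leq h-1$. For $j>i$ it lies in a small half. For $1\leq j\leq i$ the cone $(E_j,E)$ is large, since it contains $(E',E)$. If $j\geq2$, the complementary half $(E_{j-1},E_j)$ is therefore small. If $j=1$, a supporting form at $E_1$ has $\Lambda(E_0)=\Lambda(E_1)-\Lambda(E)>\ep/2$, and Lemma~\ref{absorb}(a) applies.

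Let $\Lambda_E$ be the piece of $A$ next to $E$ on this side. Write $\Lambda_E(E_0+rE)=A(E)(r-\tau)$. Largeness of $(E_1,E)$ gives $\tau>\frac12$. Put $k=\lceil\tau\rceil+1$, so that $u(r)\geq\ep+\ep(r-k)$ for $r\geq k$.

\emph{The side of $E'$.} Suppose first that $u\geq\ep$ everywhere. At a minimum of $u$, use Lemma~\ref{absorb}(a) to the left and (b) to the right. This gives $\sigma\leq k\Phi+(\Phi-1)+2$.

Otherwise the minimum lies in one interval $(j-1,j)$ with $j\leq k$, which contributes at most $h-1$. Outside its closure, $u>\ep$ and is monotone. Use (a) to the left of $j-1$ and (b) to the right of $j$. Each of the other $k-1$ intervals up to $k$ then contributes at most $\Phi(n-1)$. The point $j$ contributes $1$, and the remainder at most $\Phi$. In both cases this side contributes at most
\begin{equation}
I_k=\max\{(k+1)\Phi+1,\ (k-1)\Phi(n-1)+\Phi+h\}\leq k\Phi+h .
\end{equation}

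\emph{The other side.} It lies in both cones $(E,E-E')$ and $(E,-E_1)$. We have $\Lambda_E(E-E')>\ep/2$ and $\Lambda_E(-E_1)=A(E)(\tau-1)$, with $\tau-1>k-3$. Lemma~\ref{absorb}(a) and~\eqref{Nsigma} give
\begin{equation}\label{Nk}
N_x\leq I_k+P\big(\ep,\ \ep\max\{\tfrac12,k-3\}\big)+e .
\end{equation}
Evaluating $\Lambda_E$ on the vector $(0,\pm1)$ on this side gives
\[
s:=A(E)\big(m(E)\tau+m(E_0)\big)\leq1 .
\]
If $m(E)\geq2$, then $\tau\leq(n+1)/2$ and $k\leq\lfloor n/2\rfloor+2$. If $m(E)=1$, then $k\leq n+1$, and the second term of~\eqref{Nk} may be replaced by $P(\ep,s)$.

\emph{Evaluation.} For $n=6$ the first two terms of~\eqref{Nk} are as follows, and $e=1$.
\[
\begin{array}{c|cccccc}
k&2&3&4&5&6&7\\\hline
I_k&45&55&65&75&85&97\\
P&22&22&11&5&3&2
\end{array}
\]
So $N_x\leq M_0$ when $k\leq\lfloor n/2\rfloor+2$, and $N_x\leq M_1$ always. For $n\geq7$, the right side of~\eqref{Nk} is at most $3\Phi+2h+e$, $5\Phi+h+e$ or $(k+\frac12)\Phi+h+e$, according as $k\leq3$, $k=4$ or $k\geq5$. By~\eqref{num}, again $N_x\leq M_0$ when $k\leq\lfloor n/2\rfloor+2$.

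For larger $k$ we have $m(E)=1$ and $\tau>\lfloor n/2\rfloor+1$. Then $s=A(E)\tau$ is the absolute slope at $E$, and we get $s>\frac12$ and $A(E)<\frac14$. Since $P(\ep,s)\leq n/2$, the bound $N_x\leq M_1$ follows for $n\geq7$ too.

Suppose in addition that $w_x>\ep/2$. Lemma~\ref{absorb}(a) with $\Lambda=w_xm$ bounds the open edge by $\Phi(2n-1)\leq2h$. The outer rays contribute at most $n/2$ and $h-1$, the latter because the edge is large. Hence $N_x\leq3h+n/2+e\leq M_0$, and the fiber is not long.
\end{proof}

\begin{lemma}\label{switch}
The ruling can be chosen to have at most one long fiber.
\end{lemma}

\begin{proof}
Suppose first that a ruling has two sections whose log discrepancies have sum below $\frac12$. Each has weight above $\frac12$. In a long fiber, the directions at $E$ other than the edge have total weight $1-s<\frac12$. Both sections would thus lie beyond the other end of the edge. Their weights add up to more than $1$, so $w$ would still decrease there, which is impossible. This ruling has no long fiber.

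It remains to produce such a ruling from two long fibers, with endpoints $E$ and $\bar E$. Contract $Z$ fiberwise to a Hirzebruch surface $\mathbb F_j$, keeping these two components of multiplicity one. If $j=0$, they are sections of the other ruling and we are done.

If $j\geq1$, let $C$ be the negative section and $D$ the rest of the horizontal boundary. Adjunction gives $j\,a(C)\leq c+\bar c$. Here $c$ is $a(E)$ minus the intersection number of $D$ and $C$ at $C\cap E$, and $\bar c$ is defined likewise. By~\eqref{w}, the function $w$ has asymptote $a(C)r+c$ on the ray from $E$ to $C$.

If one of the two rays avoided the edge containing $\xi_x$, its slope would exceed $\frac12$. This would give $a(C)>\frac12>c+\bar c$. So both rays pass through the minima, and $c,\bar c<\ep/2$ by convexity. This contradicts $a(C)\geq\ep$.
\end{proof}

\section{Bounding the Picard number}\label{sec:global}

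Choose the ruling by Lemma~\ref{switch}, and put $N=\sum N_x$. Let $\eta$ be the sum of $\eta_x$ over the minor fibers, which together contribute at most $4n\eta$. We show that $N<(2n+4)\Phi$ in every case except that of Section~\ref{sec:two}. A major fiber has $\eta_x\geq\frac23$, so there are at most three. If there is none, then $N\leq8n$.

\subsection{Several major fibers}\label{sec:several}

If there are three, each has $w_x=\frac13$ and $\delta_x=0$, and $\eta=0$. By~\eqref{shallow}, $N\leq12\Phi+3+3e$.

If there are two, labeled $1$ and $2$, then $\delta_1+\delta_2+\eta=w_1+w_2$.

\emph{Both are steep.} Then $4n\eta<8$, so $N\leq M_0+M_1+7$. This is $188<192$ for $n=6$. For $n\geq7$ it is below $(2n+4)\Phi$ by~\eqref{num}.

\emph{Only the first is steep.} Then $L_2\leq2n(w_1+\ep-\eta)$. This is at most $3-2n\eta$ if the first fiber is long, and at most $4-2n\eta$ otherwise. If $2n\eta<1$, the minor fibers contribute at most $1$. If $2n\eta\geq1$, the bound on $\ell_2$ drops by one, while $4n\eta\leq4n(\frac17+\frac13)<\Phi$. Since $M_0+\Phi\leq M_1$, Lemma~\ref{flat} gives
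\begin{equation}\label{mixed}
N\leq M_1+5\Phi+h+e+1 .
\end{equation}
This is $185$ for $n=6$. For $n\geq7$ it is at most $(n+6)\Phi+2h+n+1$, which is below $(2n+4)\Phi$ by~\eqref{num}.

\emph{Neither is steep.} Now $L_1+L_2\leq4$, each $L_i\leq2+2n/3$, and $4n\eta\leq8n/3$. If both $L_i$ are positive, then $\ell_1+\ell_2\leq5$ and
\[
N\leq9\Phi+2h+2e+8n/3 .
\]
If $L_2\leq0$, say, then $w_2\geq\ep$, so the second fiber is not mild. In that case
\[
N\leq(\lceil2n/3\rceil+8)\Phi+h+1+2e+8n/3 .
\]
For $n=6$ these bounds are $172$ and $186$. For $n\geq7$ they are below $17\Phi$ and $(\lceil2n/3\rceil+13)\Phi$, which suffices.

\subsection{One major fiber}\label{sec:one}

Let the major fiber lie over $x_0$, and drop its index. Then $\delta=1+w_{x_0}-\eta$, so
\begin{equation}\label{Lone}
L\leq2n+2-2n\eta .
\end{equation}
If the fiber is steep, then $N\leq M_1+5n$, which is smaller than~\eqref{mixed}. If it is mild, the second bound in~\eqref{mild} drops by $\Phi/2$ for each unit of $2n\eta$, while the minor fibers gain only $2$. Hence $N\leq(\frac{3n}2+4)\Phi+h+e+1<(2n+4)\Phi$.

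Now let the fiber be shallow or folded, so that $w_{x_0}\geq\ep/2$. We claim that $L\leq2n$, unless $\lambda<\frac{1+\ep}2$ and $z_1,z_2$ are sections. If $\lambda\geq\frac{1+\ep}2$, then
\[
L\leq\Theta(1+\tfrac\ep2)+1\leq\tfrac{39}{35}(n+\tfrac{19}5)+1\leq2n .
\]
If $\lambda<\frac{1+\ep}2$, then $b_1,b_2$ exceed all other weights, so $\{z_1,z_2\}$ is Galois stable. If these points are not sections, they form an irreducible bisection, which ramifies over some $x\neq x_0$. There they separate at a fixed point with $m=2$. On the path from a counted integer point to this point, $w$ has slope at most $\lambda-1$ over a length of at least $\frac12$. Hence
\begin{equation}\label{bis}
\eta\geq1-w_x\geq\tfrac12(1-\lambda).
\end{equation}
This gives $2n\eta>\frac52$, and the claim follows from~\eqref{Lone}.

Suppose $L\leq2n$. If $2n\eta<3$, the minor fibers contribute at most $5$. Beyond this range,~\eqref{Lone} lowers the bound on $\ell$ by one for each unit of $2n\eta\leq8n/3$, until it reaches $1$. Thus~\eqref{shallow} gives $N\leq(2n+3)\Phi+e+6<(2n+4)\Phi$.

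\subsection{Two sections and sharpness}\label{sec:two}

We are left with a single major fiber and two sections $z_1=0$, $z_2=\infty$ with $\lambda<\frac{1+\ep}2$. In every fiber the line joining them is the main line, and no fiber is folded. So the major fiber is shallow. Each side direction contributes at most $\lfloor\beta/A\rfloor$, and the side weights add up to $\lambda$.

By~\eqref{w}, the two asymptotes of $w$ are $c_x-a_2r$ and $c'_x+a_1r$, where $c_x'=c_x-\sum_{j\geq3}b_j\ord_xz_j$. The product formula gives
\[
\sum_x(1-c_x)=\sum_x(1-c'_x)=2 .
\]
Multiply $z$ by a rational function of $t$ so that, for each $x\neq x_0$, the counted integer points on the line are $r=0,\dots,k_x$. Then $c_x\leq1$ and $c_x'\leq1-a_1k_x$. With $k=\sum_{x\neq x_0}k_x$, the major fiber therefore satisfies
\begin{equation}\label{asym}
w(r)\geq\max\{-a_2r-1,\ a_1(r+k)-1\}.
\end{equation}

Put $k_0=\min(k,2n+2)$. The interval $[-n-1,\,n+1-k_0]$ has at most $(2n+2-k_0)\Phi+1$ counted points. By~\eqref{asym}, the two outer rays have at most $P(\ep,a_1)$ and $P(\ep,a_2)$. Comparing the pairs $(u,1)$ with those for $a_i=\ep$ shows that $P(\ep,a_i)\leq\Phi-\lceil na_i\rceil$. The side directions add at most $\lfloor n\lambda\rfloor$. Hence
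\begin{equation}\label{exact}
N_{x_0}\leq(2n+4-k_0)\Phi .
\end{equation}

A minor fiber has at most $k_x$ counted half-integers, by Lemma~\ref{cones}. It has at most one counted point off the line, since $\lambda<\frac23$. If it has one, then $w\leq\lambda$ at an integer point, and $w\leq\lambda+a_1<1$ at the next, so $k_x\geq1$. Thus $N_x\leq3k_x$.

For $k\leq2n+2$ we obtain $N\leq(2n+4)\Phi-k(\Phi-3)$. For larger $k$ we have $N\leq2\Phi+16n/3$. This proves the inequality in Theorem~\ref{main}.

Suppose that equality holds. Then $k=0$, all other fibers are irreducible, and $na_1,na_2$ are integers. The points $r=\pm(n+1-\ep)$ are counted, so $w\leq\ep$ there. By~\eqref{asym}, this forces $a_1=a_2=\ep$. The side directions contribute $2$ with total weight $2\ep$. So every break of $w$ is at an integer point with $w=\ep$, and its jump is a multiple of $\ep$. Together with~\eqref{asym}, this gives
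\begin{equation}\label{extremal}
w(r)=\max\{\ep,\ \ep|r|-1\}.
\end{equation}
There is also one counted point off the line at each of $r=\pm(n+1)$. These are exactly the fiber components of $Z_n$, and the torus acts transitively on the choices of the two blowup points. Hence $Z\cong Z_n$.

Conversely, on $\PP^1\times\PP^1$ take
\begin{equation}
B=(1-\ep)\big(\{t=0\}+\{z=0\}+\{z=\infty\}\big)+\ep\,\{t^{n+1}(z^2+1)+z=0\}.
\end{equation}
Then $n(K+B)\sim0$, and the support of $B$ is smooth away from $t=0$. Over $t=0$ the function $w$ is~\eqref{extremal}, with a side direction of weight $\ep$ at each break. So the pair is $\ep$-lc, its terminal model is $Z_n$, and $N=(2n+4)\Phi$. This completes the proof of Theorem~\ref{main}.

\section{Bounding the tensor sector}\label{sec:tensor}

Together with the pair constructed in~\cite{BL}, Theorem~\ref{main} gives $T\leq193$ for every rational base. To prove Theorem~\ref{gap}, we take $n=6$ and show that $N\leq181$ unless $Z\cong Z_6$.

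\subsection{The pair of a Weierstrass model}

Let $B=\frac1{12}\dv(\alpha F^3+\alpha'G^2)$, with $\alpha,\alpha'$ very general. At each point, $\min(3\,{\rm mult}\,F,\,2\,{\rm mult}\,G)\leq10$. By Bertini's theorem, $B$ has multiplicity below $1$ everywhere. So $(Z,B)$ is already terminal and is $\frac16$-lc. Its coefficients lie in $\{\frac1{12},\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56\}$, and all slopes lie in $\frac1{12}\ZZ$. This improves three estimates.
\begin{itemize}
\item A mild fiber has slopes at least $\ep/2$ at the ends of its edge. So $N_x\leq3h-2+e=68$, and it can be treated as a steep fiber that is not long.
\item A long fiber has $N_x\leq98$. Indeed, in Lemma~\ref{steep}, $k=7$ gives $s>\frac56$ and hence $P(\ep,s)=0$.
\item If $\lambda\geq\frac7{12}$, then $\Theta_0\leq\frac{46}5$. For $a_1=\frac16$ the other weights are at most $\frac12$ and add up to $\frac76$, and for $a_1\geq\frac14$ we use~\eqref{theta}. Only $s=0$ and $s=\frac1{12}$ occur in~\eqref{loss}. We may therefore take $\Theta=\frac{46}5\cdot\frac{66}{65}<9.35$.
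\end{itemize}

We now repeat the cases of Sections~\ref{sec:several} and~\ref{sec:one}. With no major fiber, or three, $N\leq150$.

Consider two deep fibers. If one is long, then $\eta\leq\frac1{12}+\frac17<\frac13$. The second part of Lemma~\ref{minor} gives $N\leq98+81+2=181$. If neither is long, then $N\leq162+7$.

For a deep fiber and a shallow or folded one,~\eqref{shallow} gives $N\leq\max(98+75,\,81+87)$. For two shallow or folded fibers, $\ell_1+\ell_2\leq7$ and $N\leq176$. A single deep fiber gives $N\leq128$.

A single folded fiber has $\ell\leq12$, so~\eqref{folded} and~\eqref{Lone} give $N\leq176+5$. A single shallow fiber outside Section~\ref{sec:two} has $\ell\leq11$. For $\lambda\geq\frac7{12}$ this follows from $L\leq11.35-2.65\,w_{x_0}<11$. For a bisection we have $\lambda\leq\frac12$, and it follows from~\eqref{Lone} and~\eqref{bis}. Then $N\leq170+7$.

\subsection{The gap and its sharpness}

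It remains to treat Section~\ref{sec:two}, where we may assume that the major fiber is reducible. If $a_2\geq\frac14$, the interval used for~\eqref{exact} can start at $-5$ instead of $-7$, and $N\leq168$.

Let $a_1=a_2=\frac16$. The two sections are fixed curves of the pencil, so the ruling and the main line can be chosen independently of $\alpha,\alpha'$. On this line $w=\max(w_F,w_G)$, where $w_F$ and $w_G$ are the weight functions of $\frac14\dv F$ and $\frac16\dv G$. If one of $F,G$ is zero, we omit it. The linear pieces of $w_F$ have coefficients in $\frac14\ZZ$, and those of $w_G$ in $\frac16\ZZ$. Both asymptotes thus come from $w_G$, and
\[
d=6(c_{x_0}+1)+6(c'_{x_0}+1)=6\sum_{x\neq x_0}(2-c_x-c_x')
\]
is an integer with $d\geq k$. The proof of~\eqref{exact} gives $N_{x_0}\leq12(16-\min(d,14))$.

If $d\geq2$, then $N\leq174$. If $d=1$, each minor fiber has $w\geq\frac12(c_x+c_x')\geq\frac{11}{12}$. Then $N_x=k_x$, and $N\leq180+1$.

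If $d=0$, the only possible slopes are $0$ and $\pm\frac16$. So $w=\max\{w_{x_0},\frac16|r|-1\}$, with $w_{x_0}=\frac16$ or $w_{x_0}\geq\frac14$. In the latter case $N\leq14\Phi(4)+24=108$. In the former, $w=w_G$ near $r=\pm7$, so $\frac16\dv G$ has a side direction of weight $\frac16$ at each of these points. Also $w_F\leq0$ there. The next integer point in that direction has $w_G=1$ and $w_F\leq1$, so it is counted. Thus $N=192$ and $Z\cong Z_6$.

Finally, on $\PP^1\times\PP^1$ take $F=0$ and
\begin{equation}
G=t^5z^5(t^7z^2+z+t^7)\qquad\text{or}\qquad G=t^5z^5\big(t^7z^2+z+t^6(t-1)\big).
\end{equation}
On the terminal model of $\frac16\dv G$, the section $G$ has multiplicity below $6$ everywhere. The first choice gives $Z_6$. For the second, $w=\frac16$ on $[-7,6]$ over $t=0$, so $N_0=180$. The only other blowup is at $(t,z)=(1,0)$. Hence $N=181$ and $T=182$. This proves Theorem~\ref{gap}.

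\section{Conclusions and outlook}\label{sec:outlook}

The extremal Picard number has a simple origin. The two sections of $Z_n$ allow a stretch of length $2n+2$ on which the weight function takes its smallest permitted integer-point value. Each unit of this stretch carries one Farey sequence of order $n$, and the two ends supply two more. The results are
\begin{equation}
\begin{aligned}
\rho(Z)&\leq(2n+4)\Phi(n)+2&&\text{for rational $\tfrac1n$-lc pairs with $n\geq6$},\\
T&=193\ \text{ or }\ T\leq182&&\text{for smooth rational bases without non-minimal points}.
\end{aligned}
\end{equation}
Both are sharp, and neither uses a classification of singularities or of field theories.

Our numerical estimates do not cover $n\leq5$. They also do not give the exact maximum for $\ep$ strictly between consecutive reciprocals. The abelian vector bounds reviewed in~\cite{Lee} are a separate problem, which we have not addressed.

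\end{document}
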